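# A FOURIER RESTRICTION THEOREM FOR CONVEX HYPERSURFACES OF FINITE TYPE

Claude

*Autonomous unpublished manuscript*

**Abstract.** For smooth convex hypersurfaces of finite line type, the sharp $L^2$ Fourier restriction estimates are classical. Beyond $L^2$, sharp results at points of vanishing curvature have relied on a special form of the defining function. We treat all such hypersurfaces, in every dimension, and determine the set of $L^p\to L^q$ extension estimates up to its boundary in a range $q>q_h$ which depends on the height $h$. One always has $q_h\le 10/3$, and $q_h$ is Tao's bilinear exponent when the curvature does not vanish. If $h\ge 7/3$, the restriction on $q$ is vacuous. The extra necessary condition found by Buschenhenke, Müller and Vargas for model surfaces in $\mathbb R^3$ turns out to be an integrability condition for the areas of caps. The proof combines a weighted Stein–Tomas inequality with the planar two-ends Furstenberg estimate.

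**Contents.** 1. Introduction. 2. Scaling and the geometry of caps. 3. An estimate in terms of one velocity. 4. Passage to a local estimate. 5. Globalization and $\varepsilon$-removal. 6. Dyadic summation.

## 1. Introduction

Stein's restriction problem asks for the $L^p\to L^q$ mapping properties of the operator $f\mapsto\widehat{f\,d\sigma}$, where $d\sigma$ is the surface measure of a hypersurface in $\mathbb R^{d+1}$. For non-vanishing curvature, the planar case is due to Fefferman, Stein and Zygmund [F70], [Z74], and the case $p=2$ to Stein and Tomas (see [St93]). Following Wolff's work on the cone [W01], Tao [T03] reached $q>2(d+3)/(d+1)$ for positive principal curvatures. Among the later improvements we mention that of Wang and Wu [WW24]. Recent preprints give the full range for positively curved surfaces in $\mathbb R^3$ [O26] and for spheres (see [C26] and the work cited there).

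Less is known when the curvature degenerates. For $p=2$, Ikromov and Müller [IM16] settled a class of surfaces in $\mathbb R^3$ which contains all analytic ones. Iosevich [I99] settled convex hypersurfaces of finite line type in all dimensions, by means of the decay estimate of Bruna, Nagel and Wainger [BNW88].

For general $p$, Buschenhenke, Müller and Vargas [BMV17] studied surfaces modelled on the graph of $\xi_1^{m_1}+\xi_2^{m_2}$. They obtained sharp results for $q>10/3$, discovered an additional necessary condition, and raised the question of perturbations depending on both variables. Stovall [Sto17] treated certain hypersurfaces of revolution. Schwend and Stovall [SS21] proved estimates above rectangles and applied them to the graphs of $\sum|\xi_j|^{\beta_j}$; for hyperbolic rectangles see Jin [J26]. In all these examples the degenerate set is a point or a union of linear subspaces. In general it is curved, and the flat directions rotate along it.

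In this article we assume nothing beyond convexity and finite type.

### 1.1. Statement of the result

Let $d\ge2$, let $B\subset\mathbb R^d$ be a closed ball, and let $\phi$ be smooth and convex near $B$. We assume that $\phi$ is of *finite line type*: there is an $m$ such that $\sum_{j=2}^m|\partial_\omega^j\phi(\xi)|>0$ for all $\xi$ and all unit vectors $\omega$. Put
$$Ef(x,t)=\int f(\xi)\,e^{i(x\cdot\xi+t\phi(\xi))}\,d\xi .$$
For small $\delta>0$, the *cap* of height $\delta$ at $\xi$ and its area are
$$S(\xi,\delta)=\{\xi':\phi(\xi')-\phi(\xi)-\nabla\phi(\xi)\cdot(\xi'-\xi)<\delta\},\qquad v(\xi,\delta)=|S(\xi,\delta)|.$$
The *height* of $\phi$ is
$$h=\inf\Big\{s>0:\ \sup_{\xi\in B}v(\xi,\delta)^s=O(\delta)\text{ as }\delta\to0\Big\}\in\Big[\frac2d,\frac md\Big].$$
We put $q_h=10/3$ if $h\ge1$, and
$$q_h=2+\max\Big\{\frac4{k+2},\frac{2hk}{k+1}\Big\}\quad\text{if }\ \frac2{k+1}\le h<\frac2k,\quad k=2,\dots,d-1.$$

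**Theorem 1.1.** *Let $1\le p\le\infty$ and $q_h<q<\infty$, and assume that*
$$\frac1{p'}>\frac{h+1}q.\tag{1.1}$$
*If $q\le\min\{4,h+2\}$, in which case (1.1) forces $p>q$, assume also that for some $\gamma>0$*
$$\big\|v(\cdot,\delta)^{q-2}\big\|_{L^r(B)}=O(\delta^{1+\gamma}),\qquad\frac1r=1-\frac qp.\tag{1.2}$$
*Then $E$ is bounded from $L^p(B)$ to $L^q(\mathbb R^{d+1})$.*

*Conversely, let $E$ be bounded from $L^p$ of a neighborhood of $B$ to $L^q$. Then $1/p'\ge(h+1)/q$, and if $p>q$, then (1.2) holds with $\gamma=0$.*

**Remarks 1.2.**

(i) If the necessary conditions hold at $(p,q)$, then (1.1) and, for $p>q$, also (1.2) hold at $(\tau p,\tau q)$ for every $\tau>1$. For the boundary of a convex body, covered by finitely many graphs, the theorem therefore determines the admissible exponents with $q>q_h$ up to the boundary. If $h\ge7/3$, then (1.1) already implies $q>q_h$.

(ii) One has $q_h\le2+4h/(2+h)<2+2h$, and $2+2h$ is the exponent in Iosevich's theorem. So for every hypersurface of our class the theorem goes beyond the $L^2$ theory. For $h=2/d$ we find $q_h=2(d+3)/(d+1)$.

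(iii) Consider, near the origin, $\phi=\xi_1^2+\sum_{j=2}^d(\xi_j-\xi_1^j)^{m_j}$ with even $m_j\ge4$. Its Hessian has rank one along the moment curve. With $H=\sum_{j\ge2}1/m_j$ we have $1/h=1/2+H$, and (1.2) reads
$$\frac{q-2}2+H\Big(\frac q{p'}-1\Big)>1.$$
For $d=2$ this is $1/p+(2m_2+1)/q<(m_2+2)/2$, the extra condition of [BMV17].

(iv) The theorem is not a complete solution. It leaves open the range $q\le q_h$, and it does not include the critical line, which [BMV17] obtain for their models. For non-vanishing curvature and for particular model surfaces, smaller values of $q$ are known.

### 1.2. Necessary conditions

We use the properties of caps collected in Lemma 2.1. If $S=S(\xi,\delta)$, then $|E1_S|\gtrsim|S|$ on a set of measure $\sim(\delta|S|)^{-1}$. Boundedness of $E$ thus gives $v(\xi,\delta)^{q/p'-1}\lesssim\delta$, so that $q/p'\ge h+1$.

Next let $p>q\ge2$. Choose a maximal disjoint family of caps $S_i$ of height $\delta$ centered in $B$, and test $E$ on $\sum\pm c_i1_{S_i}$. Khintchine's inequality yields
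$$\sum_i c_i^q|S_i|^{q-1}\lesssim\delta\,\Big\|\sum_i c_i1_{S_i}\Big\|_p^q .$$
By duality, $\sum_i|S_i|^{1+(q-2)r}\lesssim\delta^r$. Fixed dilates of the $S_i$ cover $B$, and $v(\cdot,\delta)\sim|S_i|$ on the dilate of $S_i$. This gives (1.2) with $\gamma=0$.

### 1.3. Strategy of the proof

The wave packets of a degenerate hypersurface have eccentric cross-sections whose orientation varies with the frequency. We avoid their geometry by localizing in a single spatial variable $e\cdot x$. The packets then become strips in the $(e\cdot x,t)$-plane, all of the same width, with velocity $\partial_e\phi$.

In Section 3 we prove a Stein–Tomas inequality weighted by the density of these strips. Together with a planar incidence theorem, it bounds $Ef$ in terms of the distribution of $\partial_e\phi$ under $|f|^2d\xi$. In Section 4 we split $f$ into parts, on each of which some velocity is well spread. The geometric input, prepared in Section 2, is that the Hessian of a strictly convex polynomial has rank at most $k$ only on a set of dimension at most $k$.

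The idea of combining decoupling with a two-ends Furstenberg inequality is due to Wang and Wu [WW24], and the separation of local from global contributions goes back to Wolff [W01]. Our weighted inequality is a variant of the refined decoupling of [GIOW20], and the iteration proving it follows Pramanik and Seeger [PS07].

Implicit constants may depend on $\phi$, on the exponents, and on fixed parameters such as $\varepsilon$, $M$, $N$ and $\eta$. They never depend on $f$, on the heights, or on the scales $R$ and $T$.

## 2. Scaling and the geometry of caps

### 2.1. Normalized phases

All points $\xi$ lie in a small neighborhood of $B$, and all heights are sufficiently small. The closed unit ball is denoted by $\mathbb B$. By [BNW88, §2], for unit vectors $\omega$ and small $|\tau|$,
$$\phi(\xi+\tau\omega)-\phi(\xi)-\tau\,\partial_\omega\phi(\xi)\sim\sum_{j=2}^m|\partial_\omega^j\phi(\xi)|\,|\tau|^j.\tag{2.1}$$
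In particular, caps are essentially symmetric. John's theorem provides matrices $A=A(\xi,\delta)$, Borel in $\xi$, with $\xi+A\mathbb B\subset S(\xi,\delta)\subset\xi+CA\mathbb B$. Put
$$\phi_{\xi,\delta}(y)=\delta^{-1}\big(\phi(\xi+Ay)-\phi(\xi)-\nabla\phi(\xi)\cdot Ay\big).$$
The affine coordinates of $\mathbb R^{d+1}$ in which the hypersurface is the graph of $\phi_{\xi,\delta}$ will be called *normalized coordinates*, and so will their duals.

**Lemma 2.1.**

*(i) On bounded sets the derivatives of $\phi_{\xi,\delta}$ are uniformly bounded. As $\delta\to0$, these functions approach, in $C^\infty$ and uniformly in $\xi$, a compact set $\mathcal P$ of convex polynomials of degree at most $m$ with injective gradient.*

*(ii) For $0<\tau\le1$,*
$$\|A(\xi,\tau\delta)^{-1}A(\xi,\delta)\|\lesssim\tau^{-1/2},\qquad\|A(\xi,\delta)^{-1}A(\xi,\tau\delta)\|\lesssim\tau^{1/m}.$$

*(iii) If $\xi'\in S(\xi,M\delta)$, then $A(\xi',\delta)^{-1}A(\xi,\delta)$ and its inverse are $O_M(1)$.*

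*Proof.* Formula (2.1) gives (ii) and $\|A\|\lesssim\delta^{1/m}$. It also shows that the Taylor terms of $\phi_{\xi,\delta}$ of degree at most $m$ are bounded on $\mathbb B$. The derivatives of higher order are $O(\delta^{1/m})$. Every limit $P$ is therefore a convex polynomial, with $P(0)=0$, $\nabla P(0)=0$ and $\{P<1\}$ bounded. If $P$ were affine on a segment, it would be affine on a line. By convexity it would then vanish on the parallel line through $0$. So $P$ is strictly convex, which proves (i).

If $\xi'\in S(\xi,M\delta)$, then (i) shows that $S(\xi,M\delta)\subset S(\xi',C_M\delta)$. In particular we may interchange $\xi$ and $\xi'$, and (iii) follows from (ii). $\square$

Let $\kappa_1(\xi,\delta)\ge\dots\ge\kappa_d(\xi,\delta)$ be the eigenvalues of $\nabla^2\phi_{\xi,\delta}(0)$, and put $\kappa_{d+1}=0$. The quadratic term in (2.1) shows that
$$\kappa_j(\xi,\delta)\ge\eta\quad\Longrightarrow\quad v(\xi,\delta')\lesssim_\eta(\delta'/\delta)^{j/2}\,v(\xi,\delta)\quad\text{for }\delta'\le\delta.\tag{2.2}$$

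A *piece of height $\delta$* is a Borel set $Y$ with $Y\subset S(\xi,M\delta)$ for some $\xi\in Y$, where $M$ is a fixed constant. For fixed $\tau>0$ it splits into $O(1)$ sets $Y'$ with $\xi'\in Y'\subset\xi'+A(\xi',\tau\delta)\mathbb B$. A partition into pieces of height $\delta$ is *regular* if every cap of height $O(\delta)$ meets $O(1)$ of them. Such partitions arise from maximal disjoint families of caps.

A vector $e\neq0$ is *adapted* to $Y$ if $|A(\xi,\delta)^{-1}e|\le M\delta^{-1/2}$. By Lemma 2.1 it is then adapted to all subpieces of smaller height, with a uniform constant. So for $\xi\in Y$ and $\delta'\le\delta$, the segment $\xi+[-\delta'^{1/2},\delta'^{1/2}]e$ lies in a cap $S(\xi,C\delta')$, on which
$$|\partial_e\phi-\partial_e\phi(\xi)|\lesssim\delta'^{1/2},\qquad|\partial_e^j\phi|\lesssim\delta'^{\,1-j/2}\quad(j\ge2).\tag{2.3}$$

### 2.2. Decoupling near points of low rank

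We use the theorem of Bourgain and Demeter [BD15]. Consider a compact $C^2$ hypersurface in $\mathbb R^{n+1}$ with definite second fundamental form, and cut its $\rho^2$-neighborhood into the usual slabs of diameter $\sim\rho$. If the $F_i$ have spectra in distinct slabs and $2\le r\le2+4/n$, then
$$\Big\|\sum F_i\Big\|_r^2\le C_\varepsilon\,\rho^{-\varepsilon}\sum\|F_i\|_r^2 .$$
By Minkowski's inequality this remains true for cylinders over the slabs.

**Lemma 2.2.** *Let $1\le k\le d$, $2\le r\le2+4/k$, $\varepsilon>0$ and $D\ge1$. There is an $\eta>0$ with the following property. Suppose that $\delta\le\eta$, that $\xi\in Y\subset\xi+A(\xi,\delta)\mathbb B$, and that $\kappa_{k+1}(\cdot,\delta)\le\eta$ on $Y$. Then $Y$ has a finite partition into sets with $\xi_i\in Y_i\subset\xi_i+A(\xi_i,\delta_i)\mathbb B$, where the $\delta_i\in[\eta\delta,\delta/2]$ are dyadic, such that*
$$\Big\|\sum F_i\Big\|_r^2\le D^{-1}\sum(\delta/\delta_i)^\varepsilon\,\|F_i\|_r^2\tag{2.4}$$
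*whenever, in the normalized coordinates at $(\xi,\delta)$, the spectrum of $F_i$ lies within $\eta$ of the graph over $Y_i$.*

*Proof.* Fix $P\in\mathcal P$. On any submanifold of $\mathbb R^d$, the restriction of $\nabla^2P$ to the tangent space is definite on a dense set. Otherwise its kernel has constant positive dimension on some open subset, and we find a curve $y(\tau)$ with $\langle\nabla^2P\,\dot y,\dot y\rangle=0$. Since $\nabla^2P\ge0$, the gradient is constant along this curve, which is impossible. In particular, the set $Z_P=\{y\in\mathbb B:\operatorname{rank}\nabla^2P(y)\le k\}$ has dimension at most $k$.

We claim the following for every compact semialgebraic $Z$ of dimension $n\le k$ and all $\varepsilon,\rho_0>0$. Some neighborhood of $Z$ has a finite Borel partition into sets $Z_i$ with $\operatorname{diam}Z_i\le\rho_i\le\rho_0$, such that
$$\Big\|\sum F_i\Big\|_r^2\le\sum\rho_i^{-\varepsilon}\|F_i\|_r^2\tag{2.5}$$
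if the spectrum of $F_i$ is sufficiently close to the graph of $P$ over $Z_i$.

For $n=0$ use the Cauchy–Schwarz inequality and take the $\rho_i$ small. For $n\ge1$, let $Z^0$ be the set of points near which $Z$ is an $n$-dimensional $C^3$ manifold on whose tangent spaces $\nabla^2P$ is definite. Then $Z\setminus Z^0$ is compact, semialgebraic and of smaller dimension. We apply the claim to it inductively, with $\varepsilon/2$ and a smaller $\rho_0$. What remains of $Z$ is covered by finitely many small patches of $Z^0$. On a patch around $y_0$, let $\pi$ be the orthogonal projection to the tangent space at $y_0$. The linear map
$$(y,\tau)\mapsto\big(\pi y,\ \tau-\nabla P(y_0)\cdot y\big)$$
takes the graph over the patch diffeomorphically to a hypersurface in $\mathbb R^{n+1}$ with definite second fundamental form. The Bourgain–Demeter theorem thus decouples a neighborhood of the patches into sets of diameter at most $\rho$, with constant $C\rho^{-\varepsilon/2}$. For small $\rho$ and $\rho_0$ the two families together satisfy (2.5). This proves the claim.

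Apply it to $Z_P$. Suppose that $\phi_{\xi,\delta}$ is sufficiently close to $P$ in $C^2(\mathbb B)$ and that $\eta$ is sufficiently small. By Lemma 2.1(iii), the normalized image of $Y$ then lies in $\bigcup Z_i$. Let $Y_i$ correspond to $Z_i$. By Lemma 2.1(ii) and (iii) we may take $\delta_i\sim\rho_i^2\delta$, so (2.5) implies (2.4) when $\rho_0$ is small. Finitely many of these neighborhoods cover $\mathcal P$, and hence all $\phi_{\xi,\delta}$ with small $\delta$. $\square$

Fix a Schwartz function $\chi$ on $\mathbb R$ with compact spectrum and $|\chi|\ge1$ on $[-1,1]$. Write $\chi_R(t)=\chi(t/R)$.

**Corollary 2.3.** *Let $k,r,\varepsilon,\eta$ be as in Lemma 2.2, with $D=1$, and fix a dyadic $\delta_0\le\eta$. Let $\mathcal T$ be a regular partition of a set $X$ into pieces of height $\delta'\in[1/R,\delta_0]$. Assume that $\kappa_{k+1}(\cdot,\delta)\le\eta$ on $X$ for all dyadic $\delta\in(\delta',\delta_0]$. Then, for $f$ supported in $X$,*
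$$\|\chi_REf\|_r^2\lesssim R^\varepsilon\sum_{\Theta\in\mathcal T}\|\chi_RE(f1_\Theta)\|_r^2 .$$

*Proof.* Choose a point in each $\Theta$. Apply Lemma 2.2 repeatedly to this set of points, as long as the height exceeds $\Lambda\delta'$, and let each $\Theta$ follow its point. For a large constant $\Lambda$, the condition on the spectra holds by Lemma 2.1(ii). Each final set contains $O(1)$ of the points. $\square$

### 2.3. A covering lemma

**Lemma 2.4.** *Let $0\le i<d$, $M\ge1$ and $\varepsilon>0$. There is an $\eta>0$ with the following property. Let $\delta'\le\delta\le\eta$ be dyadic, let $Y$ be a piece of height $\delta$, and let $e_1,\dots,e_i$ be adapted to $Y$ with constant $M$. Assume that on $Y$*

- *the functions $\partial_{e_1}\phi,\dots,\partial_{e_i}\phi$ are constant,*
- *the matrix $(\partial_{e_j}\partial_{e_l}\phi)_{j,l}$ is at least $\frac12I$,*
- *$\kappa_{i+1}(\cdot,\delta'')\le\eta$ for all dyadic $\delta''\in(\delta',\delta]$.*

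*Then $Y$ is covered by $O((\delta/\delta')^\varepsilon)$ caps of height $\delta'$.*

*Proof.* For $P\in\mathcal P$ and vectors $\hat e_1,\dots,\hat e_i$, let $Z$ be the set of $y\in\mathbb B$ at which
$$\partial_{\hat e_1}P=\dots=\partial_{\hat e_i}P=0,\qquad(\partial_{\hat e_j}\partial_{\hat e_l}P)\ge\tfrac12I,\qquad\operatorname{rank}\nabla^2P\le i.$$
Along a curve in $Z$ we have $\langle\nabla^2P\,\dot y,\hat e_j\rangle=0$ for all $j$. The last two conditions then force $\nabla^2P\,\dot y=0$. Hence $Z$ contains no curve. Being semialgebraic of bounded complexity, it has at most $N_0=N_0(d,m)$ points.

Now let $\rho>0$. By compactness, if $\eta$ is small, any set $Y'\subset Y$ with $\xi\in Y'\subset\xi+A(\xi,\delta'')\mathbb B$ is covered in normalized coordinates by $N_0$ balls of radius $\rho$. It therefore splits into $N_0$ sets of the same kind and of height $\sim\rho^2\delta''$. Choose $\rho$ small, with $N_0\le\rho^{-\varepsilon}$, and iterate. $\square$

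## 3. An estimate in terms of one velocity

GENERAL ASSUMPTIONS: Throughout this section $Y$ is a piece of height $\delta_*$, the vector $e$ is adapted to $Y$, and $T\ge1/\delta_*$. We write $u=\partial_e\phi$ and $\sigma=e\cdot x$. After subtracting a linear function from $\phi$, we have $|u|\lesssim\delta_*^{1/2}$ on $Y$. Subsets of the $(\sigma,t)$-plane are identified with their preimages in $\mathbb R^{d+1}$. For $\beta>0$ put
$$W_{\beta,T}=\sup\Big\{\frac{v(\xi,\delta)^\beta}{\delta}:\ \xi\in Y,\ \frac1T\le\delta\le\delta_*\Big\},\qquad[f]_T=\sup_{|I|\ge T^{-1/2}}\frac1{|I|}\int_{u(\xi)\in I}|f|^2\,d\xi,$$
where $I$ runs over intervals.

### 3.1. Wave packet decomposition

Fix a real $\psi\in C_0^\infty(-1,1)$ with $\|\psi\|_2=1$, and put $\psi_T(\tau)=T^{1/4}\psi(T^{1/2}\tau)$. The operator
$$Vf(\xi,n)=(2\pi)^{-1/2}\int f(\xi+\tau e)\,\psi_T(\tau)\,e^{i\tau n}\,d\tau$$
is an isometry from $L^2(\mathbb R^d)$ into $L^2(\mathbb R^d\times\mathbb R)$. Both $V$ and $V^*$ move $\xi$-supports by at most $T^{-1/2}e$. We refer to $(\xi,n)$ as a *packet*, and to $\sigma+tu(\xi)=n$ as its *line*.

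Let $N$ be large. For $g\in L^2(Y\times\mathbb R)$ define
$$F_g=\chi_T\,EV^*g,\qquad a_g=\iint|g|^2\,w_{\xi,n}\,d\xi\,dn,\qquad w_{\xi,n}(\sigma,t)=\Big(1+\frac{|\sigma+tu(\xi)-n|}{T^{1/2}}\Big)^{-N}.$$

**Lemma 3.1.** *Let $g$ be supported in $Y'\times\mathbb R$, where $Y'\subset Y$, and let $U$ be a union of grid squares of side at least $T^{1/2}$ in the $(\sigma,t)$-plane. Then*
$$|F_g|^2\lesssim|Y'|\,a_g,\qquad\int_U|F_g|^2\,dx\,dt\lesssim T^{-1/2}\int_Ua_g\,d\sigma\,dt.\tag{3.1}$$

*Proof.* We have $F_g=\iint g\,e^{i(x\cdot\xi+t\phi(\xi))}p_{\xi,n}\,d\xi\,dn$, where
$$p_{\xi,n}(\sigma,t)=(2\pi)^{-1/2}\chi_T(t)\int\psi_T(\tau)\,e^{i\tau(\sigma-n)+it(\phi(\xi+\tau e)-\phi(\xi))}\,d\tau.$$
Integration by parts and (2.3), with $\delta'=1/T$, give $|p_{\xi,n}|\lesssim T^{-1/4}w_{\xi,n}$. The first bound follows by Cauchy–Schwarz.

For the second, make a volume preserving linear change of variables so that $e=(1,0,\dots,0)$. By Plancherel's theorem in $x_2,\dots,x_d$ we may fix $\xi_2,\dots,\xi_d$. Split the range of $\xi_1$ into intervals of length $T^{-1/2}$. As above, the square of each part is at most $CT^{-1/2}$ times its share of $a_g$. These parts have boundedly overlapping spectra in $\sigma$, also after multiplication by a band-limited cutoff to an interval of length $T^{1/2}$. Summing over the parts and over such intervals gives the claim. $\square$

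### 3.2. A weighted Stein–Tomas inequality

Put $J_\beta(g)=\int|F_g|^{2+2\beta}a_g^{-\beta}\,dx\,dt$.

**Proposition 3.2.** *For $0<\beta\le2$ and $\varepsilon>0$ we have $J_\beta(g)\lesssim T^\varepsilon\,W_{\beta,T}\,\|g\|_2^2$.*

*Proof.* Plancherel's theorem and (3.1) show that, for $g$ supported in $Y'\times\mathbb R$,
$$J_0(g)\lesssim T\|g\|_2^2,\qquad J_\beta(g)\lesssim|Y'|^{\beta-\beta'}J_{\beta'}(g)\quad(0\le\beta'\le\beta).\tag{3.2}$$
If $g$ is a sum of $L$ disjointly supported functions $g_i$, then $a_g=\sum a_{g_i}$. Hölder's inequality then gives $J_\beta(g)\le L^{1+\beta}\sum J_\beta(g_i)$. We may thus split $Y$ into $O(\log T)$ parts.

We prove the assertion for $\beta\le2/k$ by downward induction on $k=d,\dots,1$. If $k<d$, we may assume that $\beta>2/(k+1)$. Take $\eta$ from Lemma 2.2 with $r=2+2\beta$ and $D$ large in terms of $N$. Then let $\Lambda$ be a large constant. If $\delta_*\lesssim1/T$, then (3.2) suffices. Otherwise a bounded subdivision allows us to assume that $\delta_*\le\eta$ is dyadic and that $Y$ is as in that lemma.

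For $\xi\in Y$ let $\delta(\xi)$ be the largest dyadic $\delta\le\delta_*$ for which $\kappa_{k+1}(\xi,\delta)>\eta$ or $\delta\le\Lambda/T$. We may assume that $\delta(\xi)$ has a constant value $\delta'$.

Consider one application of Lemma 2.2 at a height $\delta>\delta'$, with parts $g_i=g1_{Y_i}$. Work in normalized coordinates $z$. The spectrum of $F_i=F_{g_i}$ lies within $O((T\delta)^{-1/2})$ of the graph over $Y_i$. By adaptedness and (2.3), the gradient of $T^{-1/2}(\sigma+tu(\xi))$ with respect to $z$ is $O((T\delta)^{-1/2})$ as well. Hence, for large $\Lambda$, the weights $a_i=a_{g_i}$ satisfy
$$a_i(z)\le(1+\eta|z-z_0|)^N\,a_i(z_0).\tag{3.3}$$

Let $\zeta(z)=\zeta_0(\eta(z-z_0))$, where $\zeta_0\neq0$ is a fixed Schwartz function with spectrum in the ball of radius $1/2$. Apply (2.4) to the functions $\zeta F_i$, and then use Hölder's inequality with the weights $a_i(z_0)$. This yields
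$$\frac{\|\zeta\sum F_i\|_r^r}{\big(\sum a_i(z_0)\big)^\beta}\le D^{-1}\sum(\delta/\delta_i)^{3\varepsilon}\,\frac{\|\zeta F_i\|_r^r}{a_i(z_0)^\beta}.$$
We integrate in $z_0$ and use (3.3). The constant which arises does not depend on $\eta$, so it is absorbed by $D$. Thus
$$J_\beta(g)\le\sum(\delta/\delta_i)^{3\varepsilon}J_\beta(g_i).$$
Iteration gives $J_\beta(g)\lesssim T^{3\varepsilon}\sum_\Theta J_\beta(g1_\Theta)$, with disjoint pieces $\Theta$ of height $\sim\delta'$.

If $\delta'\le\Lambda/T$, which is always so for $k=d$, we conclude by (3.2) with $\beta'=0$. Otherwise $\kappa_{k+1}(\cdot,\delta')>\eta$ on $\Theta$. Let $\beta'=2/(k+1)$ and $\xi\in\Theta$. By (2.2), the quantity $W_{\beta',T}$ formed for the piece $\Theta$ is $O(v(\xi,\delta')^{\beta'}/\delta')$. So (3.2) and the induction hypothesis give
$$J_\beta(g1_\Theta)\lesssim T^\varepsilon\,\frac{v(\xi,\delta')^{\beta}}{\delta'}\,\|g1_\Theta\|_2^2 .$$
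It remains to sum over $\Theta$. $\square$

### 3.3. Induction on scales

We need the planar two-ends Furstenberg inequality, which Wang and Wu [WW24] derive from the theorem of Ren and Wang [RW23]. A slightly weakened form is enough.

**Theorem 3.3** ([WW24]). *Let $0<\alpha_2<\alpha_1<1$, and let $\mathcal L$ be a set of lines in the plane with $\Delta$-separated directions. For $l\in\mathcal L$, let $\mathcal Y(l)$ be a set of at least $\lambda/\Delta$ grid squares of side $\Delta$ in $[-1,1]^2$, at distance $O(\Delta)$ from $l$. Assume that every disc of radius $\Delta^{\alpha_1}$ meets $O(\Delta^{\alpha_2}\#\mathcal Y(l))$ of them. Then*
$$\sum_{l}\#\mathcal Y(l)\lesssim\Delta^{-\alpha_1}\lambda^{-1/2}\,\#\bigcup_l\mathcal Y(l).$$

**Proposition 3.4.** *Let $0<c\le1$, and put $q=2+2c$, $\theta=1-c/2$ and $\beta=c/\theta$. If $f$ is supported in $Y$ and $R\ge1/\delta_*$, then for every $\varepsilon>0$*
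$$\int_{|t|\le R}|Ef|^q\,dx\,dt\lesssim R^\varepsilon\,W_{\beta,R}^\theta\,[f]_R^c\,\|f\|_2^2 .$$

*Proof.* Write $\mathcal A_T(f)=W_{\beta,T}^\theta[f]_T^c\|f\|_2^2$. Choose $\varepsilon_1\ll\varepsilon$, $\varepsilon_2=\varepsilon_1^2$ and $N\ge200/\varepsilon_2$. Note that $\|f\|_2^2\lesssim\delta_*^{1/2}[f]_T$. Hence, for $\xi\in Y$,
$$v(\xi,\delta_*)^c\,\|f\|_2^{q}\lesssim\delta_*\,\mathcal A_T(f).\tag{3.4}$$

We shall pass a bounded number of times from $f$ to a function $f'=V^*(1_GVf)$, where $G$ is a set of packets at scale $T$. This enlarges $Y$ by $T^{-1/2}e$, which preserves the general assumptions. By Lemma 2.1 and (2.3), for $T'\le T$ it increases $W_{\beta,T'}$ by at most a constant factor, and $[f']_{T'}\lesssim[f]_T$.

*Reduction to squares.* Cut the strip $|t|\le R$ into squares $\mathbf Q_i$, $i\in\mathbb Z$, of side $2R$. Let $g=Vf$ at scale $R$. Let $g_i$ be the part of $g$ whose lines meet a large fixed dilate of $\mathbf Q_i$ at time $0$. Then $\sum\|g_i\|_2^2\lesssim\|f\|_2^2$, and on $\mathbf Q_i$
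$$a_{g-g_i}\lesssim R^{-100}\sum_j(1+|i-j|)^{-2}\|g_j\|_2^2 .$$
By (3.1) and (3.4), the terms $g-g_i$ contribute $O(\mathcal A_R(f))$ in total. So it suffices to estimate the integral over one square. Translations only multiply $f$ by a unimodular function.

*The base case.* If $1/\delta_*\le T\le R^\varepsilon/\delta_*$, then Plancherel's theorem and (3.4) give
$$\int_{|t|\le T}|Ef|^q\lesssim T\,\|f\|_2^2\,\|f\|_1^{2c}\lesssim R^\varepsilon\mathcal A_T(f).$$

*The inductive step.* Let $R^\varepsilon/\delta_*<T\le R$. Cut $\mathbf Q=[-T,T]^2$ into squares $\mathbf B$ of side $\sim T^{1-\varepsilon_1}$. We shall find sets $G_{\mathbf B}$ of packets, with overlap $O(T^{2\varepsilon_2})$, such that $f_{\mathbf B}=V^*(1_{G_{\mathbf B}}Vf)$ satisfies
$$\int_{\mathbf Q}|Ef|^q\lesssim T^{C\varepsilon_1}\mathcal A_T(f)+T^{\varepsilon_2}\sum_{\mathbf B}\int_{\mathbf B}|Ef_{\mathbf B}|^q.\tag{3.5}$$
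Starting from $T=R$, we reach the base case after $O(1)$ steps. The accumulated loss is $O(R^{3\varepsilon_2/\varepsilon_1})=O(R^{3\varepsilon_1})$. So (3.5) implies the proposition.

Put $g=Vf$ and $\Delta=T^{-1/2+\varepsilon_2}$, and cut each $\mathbf B$ into squares $Q$ of side $\sim\Delta T$. At the cost of a factor $\log T$, we may restrict the integral to a family $\mathcal U$ of squares on which the numbers $\int_Q|Ef|^q$ agree up to a factor $2$. We are then free to discard half of $\mathcal U$.

For each packet let $\mathcal Y$ be the set of $Q\in\mathcal U$ within distance $\Delta T$ of its line. For dyadic $\nu\ge1$, say that $\mathbf B$ has *type $\nu$* for this packet if it contains at least $\nu$ and fewer than $2\nu$ squares of $\mathcal Y$. Let $\mathcal Y_\nu$ consist of the squares of $\mathcal Y$ lying in some $\mathbf B$ of type $\nu$. There are two cases.

- If at most $T^{\varepsilon_2}$ squares $\mathbf B$ have type $\nu$, we put the packet into $G_{\mathbf B}$ for each of them. This gives the required overlap.
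- Otherwise we put the packet into the class $H_{\nu,b}$, where $b$ is dyadic and $b\le\#\mathcal Y_\nu<2b$. In this case a disc of radius $T^{1-\varepsilon_1}$ meets only $O(T^{-\varepsilon_2}\#\mathcal Y_\nu)$ squares of $\mathcal Y_\nu$.

Fix $\nu$ and $b$, and let $\lambda=b\Delta\lesssim1$. Divide the velocities into intervals of length $\Delta$, and choose one packet of $H_{\nu,b}$ from each interval which contains one. Apply Theorem 3.3 after scaling by $1/T$, separately to $O(1)$ subfamilies with separated directions. It shows that the number of these intervals is
$$O\big(T^{C\varepsilon_1}\lambda^{-1/2}b^{-1}\,\#\mathcal U\big).$$
Each interval carries $|g|^2$-mass $O(\Delta[f]_T)$. Therefore
$$\sum_{Q\in\mathcal U}\ \iint_{H_{\nu,b}\cap\{Q\in\mathcal Y_\nu\}}|g|^2\lesssim T^{C\varepsilon_1}(\lambda T)^{-1/2}\,[f]_T\,\#\mathcal U .$$
There are $O(\log^2T)$ pairs $(\nu,b)$. By Chebyshev's inequality, at least half of the squares $Q\in\mathcal U$ satisfy
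$$\iint_{H_{\nu,b}\cap\{Q\in\mathcal Y_\nu\}}|g|^2\lesssim T^{C\varepsilon_1}(\lambda T)^{-1/2}\,[f]_T\quad\text{for all }\nu,b.\tag{3.6}$$
Let $U$ be the union of these squares.

Now fix $\mathbf B$. Let $g'$ be the restriction of $g$ to those packets in $H_{\nu,b}$ for which $\mathbf B$ has type $\nu$. On a square $Q\in\mathcal U\setminus\mathcal Y$ we have $w_{\xi,n}\lesssim T^{-100}$. Hence (3.6) and (3.1) imply
$$\sup_{U\cap\mathbf B}a_{g'}\lesssim T^{C\varepsilon_1}(\lambda T)^{-1/2}[f]_T,\qquad\int_{U\cap\mathbf B}|F_{g'}|^2\lesssim T^{\varepsilon_2}\,\lambda T\,\|f\|_2^2 .$$
The same bounds, with $b=1$, hold for the packets whose set $\mathcal Y$ has no square in $\mathbf B$. Since $q=2(1-\theta)+(2+2\beta)\theta$, Hölder's inequality and Proposition 3.2 give
$$\int_{U\cap\mathbf B}|F_{g'}|^q\le\Big(\int_{U\cap\mathbf B}|F_{g'}|^2\Big)^{c/2}J_\beta(g')^\theta\,\sup_{U\cap\mathbf B}a_{g'}^{\,c}\lesssim T^{C\varepsilon_1}\mathcal A_T(f),$$
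because the powers of $\lambda T$ cancel. The packets not yet accounted for are exactly those in $G_{\mathbf B}$. Summing over $\nu$, $b$ and the $O(T^{2\varepsilon_1})$ squares $\mathbf B$, we obtain (3.5). $\square$

By summation over translates in $t$, the same bound holds for $\|\chi_REf\|_q^q$.

## 4. Passage to a local estimate

In this section and the next, $k\in\{1,\dots,d-1\}$, and the real parameters satisfy
$$k\le\ell\le k+1,\qquad\frac2{k+2}\le c\le\frac2{\ell+1},\qquad q=2+2c,\qquad s=c+\frac c\ell.\tag{4.1}$$
Note that $q-1-s=1+c-c/\ell\ge1$.

**Theorem 4.1.** *Let $|f|\le1$ and $\mu=\|f\|_2^2$. Assume that $v(\xi,\delta)^s\le K\delta$ for all heights $\delta\ge1/R$ and all $\xi$ with $f(\xi)\ne0$. Then for every $\varepsilon>0$ and all large $R$*
$$\int_{|t|\le R}|Ef|^q\,dx\,dt\lesssim R^\varepsilon K\mu^{q-1-s}.$$

The proof occupies the rest of this section. We may assume that $R$ is dyadic, and we allow losses $R^{C\varepsilon}$.

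### 4.1. Stopping heights and directions

Choose $\eta_1\ge\dots\ge\eta_{k+1}$ successively as follows. The number $\eta_1$ is small enough for Corollary 2.3 with $r=q$, which is possible since $q\le2+4/k$. For $0\le i\le k$, the number $\eta_{i+1}$ is small enough for Lemma 2.4 with $i$ vectors and $M=C\eta_i^{-1/2}$, where $\eta_0=1$. Then fix a dyadic $\delta_0\le\eta_{k+1}$.

For $i=1,\dots,k+1$, let $\delta_i(\xi)$ be the largest dyadic $\delta\le\delta_{i-1}(\xi)$ such that
$$\kappa_i(\xi,\delta)>\eta_i\qquad\text{or}\qquad\delta=1/R.$$
After splitting $f$ into $(\log R)^{O(1)}$ parts, we may assume that it is supported in a set $X$ on which all $\delta_i$ are constant and $v(\xi,\delta_{k+1})\sim v_0$ for some number $v_0$. Write $\delta=\delta_{k+2}=\delta_{k+1}$, so that
$$v_0^s\lesssim K\delta.\tag{4.2}$$
Let $j_0$ be the number of $i\in\{1,\dots,k+1\}$ with $\delta_i>1/R$. At all dyadic heights in $(\delta,\delta_0]$ we have $\kappa_{k+1}\le\eta_1$ on $X$.

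Choose successively refining regular partitions $\mathcal T_1,\dots,\mathcal T_{k+1}$ of $X$, where the pieces of $\mathcal T_i$ lie in caps whose height is a small constant multiple of $\delta_i$. Put $\mathcal T_{k+2}=\mathcal T_{k+1}$. Corollary 2.3 applies to each of these partitions.

To every $\Theta\in\mathcal T_i$ with $i\le j_0$ we attach a vector $e_i=e(\Theta)$. Let $e_1,\dots,e_{i-1}$ be the vectors of its ancestors, and pick $\xi\in\Theta$. The top $i$ eigenvectors of $\nabla^2\phi_{\xi,\delta_i}(0)$ span a space whose image under $A(\xi,\delta_i)$ contains a vector $e_i$ with
$$\partial_{e_i}^2\phi(\xi)=1,\qquad\partial_{e_i}\partial_{e_l}\phi(\xi)=0\quad(l<i).$$
It is adapted at height $\delta_i$, with constant $\eta_i^{-1/2}$. If the small constant above is chosen suitably, then by Lemma 2.1 these derivatives vary by at most $1/(4d)$ on $\Theta$. Consequently
$$\tfrac12I\le(\partial_{e_j}\partial_{e_l}\phi)_{j,l\le i}\le2I\quad\text{on }\Theta.\tag{4.3}$$
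For $\xi\in X$ let $\Theta_i(\xi)$ be the piece of $\mathcal T_i$ containing it, and put $u_i(\xi)=\partial_{e(\Theta_i(\xi))}\phi(\xi)$.

### 4.2. The counting argument

**Lemma 4.2.** *Let $0\le j\le j_0$. For each $i\le j$ and $\Theta\in\mathcal T_i$, let $I_i(\Theta)\subset\mathbb R$ be a Borel set of measure at most $L$. Then*
$$\big|\{\xi\in X:\ u_i(\xi)\in I_i(\Theta_i(\xi))\text{ for all }i\le j\}\big|\lesssim R^{C\varepsilon}\Big(\frac L{\delta_{j+1}^{1/2}}\Big)^j\,\sup_Xv(\cdot,\delta_{j+1}).$$

*Proof.* For $i\le j$ and $\Theta\in\mathcal T_{i+1}$, let $\Omega(\Theta)\subset\mathbb R^i$ be the image of $\Theta$ under $(u_1,\dots,u_i)$, intersected with the product of the sets $I_1,\dots,I_i$ of its ancestors. Put
$$N_i=\sum_{\Theta\in\mathcal T_{i+1}}|\Omega(\Theta)|,\qquad N_0=\#\mathcal T_1 .$$
Lemma 2.4, with no vectors, gives $N_0\lesssim R^\varepsilon$.

Let $\Theta\in\mathcal T_i$. By Lemma 2.4, (4.3) and regularity, a fiber of $(u_1,\dots,u_i)$ in $\Theta$ meets $O(R^\varepsilon)$ pieces of $\mathcal T_{i+1}$. For $i=k+1$ this is trivial. So the sets $\Omega(\Theta')$ of the children $\Theta'$ of $\Theta$ have overlap $O(R^\varepsilon)$. They lie in $\Omega(\Theta)\times I_i(\Theta)$. It follows that $N_i\lesssim R^\varepsilon LN_{i-1}$, and hence $N_j\lesssim R^{C\varepsilon}L^j$.

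Finally let $\Theta\in\mathcal T_{j+1}$, and foliate it by translates of the span of $e_1,\dots,e_j$. On each leaf, in the coordinates given by these vectors, $(u_1,\dots,u_j)$ is the gradient of a strictly convex function. It is therefore injective, and by (4.3) its Jacobian is $\sim1$ on $\Theta$. For $\xi\in\Theta$, the vectors $\delta_{j+1}^{1/2}A(\xi,\delta_{j+1})^{-1}e_i$ are bounded, and by (4.3) they are uniformly independent. So the leaves which meet $\Theta$ have transversal measure $O(v(\xi,\delta_{j+1})\,\delta_{j+1}^{-j/2})$. Multiply by $|\Omega(\Theta)|$ and sum over $\Theta$. $\square$

If $j_0=k+1$, we use the lemma with $j=k$ and with $j=k+1$. If $j_0\le k$, we use it with $j=j_0$. In all these cases $\delta_{j+1}=\delta$. Thus the set on which $u_i\in I_i(\Theta_i)$ for all $i\le j_0$ has measure at most
$$CR^{C\varepsilon}\,v_0\,(L/\delta^{1/2})^\ell,\tag{4.4}$$
provided that $j_0=k+1$ or $L\ge\delta^{1/2}$. We define $L$ by requiring that (4.4) equal $\mu/2$.

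### 4.3. Proof of Theorem 4.1

Write $\mu(\Theta)=\int_\Theta|f|^2$.

**Case 1: $j_0\le k$ and $L<\delta^{1/2}$.** Here $\delta=1/R$ and $\mu\lesssim R^{C\varepsilon}v_0$. For $\Theta\in\mathcal T_{k+1}$, the trivial $L^2$ and $L^\infty$ bounds give $\|\chi_RE(f1_\Theta)\|_q^q\lesssim Rv_0^c\,\mu(\Theta)^{1+c}$. By Corollary 2.3 and (4.2),
$$\|\chi_REf\|_q^q\lesssim R^{1+C\varepsilon}v_0^c\,\mu^{1+c}\lesssim R^{1+C\varepsilon}v_0^s\,\mu^{1+c-c/\ell}\lesssim R^{C\varepsilon}K\mu^{q-1-s}.$$

**Case 2: $j_0=k+1$ or $L\ge\delta^{1/2}$.** Let $\Theta\in\mathcal T_i$ with $i\le j_0$. By (4.3), the image of $|f|^21_\Theta\,d\xi$ under $u_i$ has a density. Let $I_i(\Theta)$ be the set on which this density exceeds $\mu(\Theta)/L$. Its measure is at most $L$.

Let $f_i$ be the restriction of $f$ to the points $\xi$ for which $i$ is the first index with $u_i(\xi)\notin I_i(\Theta_i(\xi))$. Then
$$f=f_1+\dots+f_{j_0}+\tilde f,\qquad[f_i1_\Theta]_R\le\frac{\mu(\Theta)}L\quad(\Theta\in\mathcal T_i),$$
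where the bracket is formed with $e(\Theta)$. By (4.4) and $|f|\le1$, we have $\|\tilde f\|_2^2\le\mu/2$.

We apply Proposition 3.4 to $f_i1_\Theta$, with $\delta_*=\delta_i$ and $e=e(\Theta)$. To bound $W_{\beta,R}$, consider first heights $\delta'\ge\delta$. Since $c\le2/(\ell+1)$,
$$\Big(\frac{v(\xi,\delta')^\beta}{\delta'}\Big)^\theta\le(K\delta')^{\frac\ell{\ell+1}}\,\delta'^{\,\frac c2-1}\le K^{\frac\ell{\ell+1}}\,\delta^{\frac c2-\frac1{\ell+1}}.$$
Heights $\delta'<\delta$ occur only when $j_0=k+1$. The condition $c\ge2/(k+2)$ means that $\beta\ge2/(k+1)$, so by (2.2) they obey the same bound up to a constant. Hence
$$\|\chi_RE(f_i1_\Theta)\|_q^q\lesssim R^\varepsilon K^{\frac\ell{\ell+1}}\,\delta^{\frac c2-\frac1{\ell+1}}\,L^{-c}\,\mu(\Theta)^{q/2}.$$
By the choice of $L$ and (4.2),
$$L^{-c}\lesssim R^{C\varepsilon}\,\delta^{-\frac c2}\,(v_0/\mu)^{\frac c\ell}\lesssim R^{C\varepsilon}\,\delta^{-\frac c2}\,(K\delta)^{\frac1{\ell+1}}\,\mu^{-\frac c\ell}.$$
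The powers of $\delta$ cancel. Corollary 2.3 now yields $\|\chi_REf_i\|_q^q\lesssim R^{C\varepsilon}K\mu^{q-1-s}$.

We repeat the argument with $\tilde f$ in place of $f$. The mass is at least halved each time, so the bounds form a convergent geometric series. $\square$

## 5. Globalization and $\varepsilon$-removal

**Theorem 5.1.** *Assume (4.1). Let $\Omega\subset B$, and suppose that $v(\xi,\delta)^s\le K\delta$ for all $\xi\in\Omega$ and all heights $\delta$. If $|f|\le1_\Omega$, then for all $\lambda,\varepsilon>0$*
$$\big|\{|Ef|>\lambda\}\big|\lesssim K\,\lambda^{-q-\varepsilon}\,|\Omega|^{q-1-s}.$$

*Proof.* We follow Tao's sparse decomposition [T99]. Write $\Phi(\xi)=(\xi,\phi(\xi))$. Finite type implies that, for $b$ supported near $B$,
$$\Big|\int e^{iz\cdot\Phi}\,b\,d\xi\Big|\lesssim\|b\|_{C^1}\,|z|^{-1/m}.\tag{5.1}$$
It also implies that $E$ maps $L^2(B)$ to $L^{q_1}$ for some finite $q_1$; for both facts see [St93, Ch. VIII]. We may assume $\lambda\lesssim1$. Since $Ef$ is Lipschitz, the level set is covered by $M\lesssim\lambda^{-C}$ unit cubes. Let $Z$ be the set of their centers.

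Fix a large integer $n$. Let $R_0=C\lambda^{-C}\gg M+1/\lambda$ and $R_{i+1}=R_i^{C_1}$, with $C_1$ large. For every $z\in Z$ there is an $i<n$ such that
$$\#\big(Z\cap B(z,R_{i+1})\big)\le M^{1/n}\,\#\big(Z\cap B(z,R_i)\big).$$
Among the points with a given $i$, choose a maximal family whose $R_i$-balls are disjoint. Each chosen point has at most $M^{1/n}$ chosen points within distance $R_{i+1}/4$. By a greedy coloring, the level set is covered by $O(nM^{1/n})$ families of balls $B(z_j,3R)$. In each family $R$ is one of the $R_i$, and the centers are $R^{C_1}/4$-separated.

For such a family let $\varphi\ge0$ be a standard mollifier at scale $R^{-2}$, and put
$$f_j=e^{-iz_j\cdot\Phi}\big((e^{iz_j\cdot\Phi}f)*\varphi\big).$$
Then $|f_j|\le1$, and $|Ef-Ef_j|\lesssim R^{-1}\ll\lambda$ on $B(z_j,3R)$. By Lemma 2.1, each $f_j$ satisfies the hypothesis of Theorem 4.1 at scale $3R$, with $CK$ in place of $K$.

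Let $T_j$ be the map $f\mapsto f_j$, preceded by a smooth cutoff equal to $1$ on $B$. Applying (5.1) to its kernel, we find
$$\|T_jT_l^*\|_{2\to2}\lesssim R^C|z_j-z_l|^{-1/m}\lesssim M^{-1}\qquad(j\ne l),$$
if $C_1$ is large. Schur's test gives $\sum\|f_j\|_2^2\lesssim|\Omega|$. Since $q-1-s\ge1$, Theorem 4.1 shows that the part of the level set covered by this family has measure
$$O\big(R^{\varepsilon'}K\lambda^{-q}|\Omega|^{q-1-s}\big)$$
for every $\varepsilon'>0$. We sum over the families, choosing first $n$ large and then $\varepsilon'$ small. $\square$

## 6. Dyadic summation. Finishing the proof

We now prove the sufficiency part of Theorem 1.1. Since $L^p(B)\subset L^{p_1,1}(B)$ for $p_1<p$, it is enough to show that
$$\|Ef\|_q^q\lesssim|\Omega|^{\alpha}\quad\text{whenever }|f|\le1_\Omega,\ \Omega\subset B,\tag{6.1}$$
for some $\alpha>q/p$. If $h<2$, let $k\in\{1,\dots,d-1\}$ be given by $2/(k+1)\le h<2/k$, and put
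$$c(s)=\max\Big\{\frac2{k+2},\frac{sk}{k+1}\Big\}.$$
Then $2+2c(h)$ equals $q_h$ when $k\ge2$, and $\max\{10/3,h+2\}$ when $k=1$. The following three cases are therefore exhaustive.

**Case 1: $h<2$ and $q>2+2c(h)$.** Choose $s\in(h,2/k)$ so close to $h$ that $q_0=2+2c(s)<q$ and $q/p'>1+s$. Put $c=c(s)$, and define $\ell$ by $s=c+c/\ell$. Either $\ell=k$ and $c\le 2/(k+1)$, or $c=2/(k+2)$ and $k\le\ell\le k+1$. In both cases (4.1) holds, with $q_0$ in place of $q$.

By the definition of $h$, Theorem 5.1 applies to every $\Omega\subset B$ with $K\lesssim1$. Since $|Ef|\le|\Omega|$, integration in $\lambda$ gives
$$\|Ef\|_q^q\lesssim|\Omega|^{q-1-s-\varepsilon}.$$
For small $\varepsilon$ this is (6.1).

**Case 2: $10/3<q\le\min\{4,h+2\}$.** For $q_0\in(10/3,q)$ put
$$w(\xi)=\sup_\delta\,\frac{v(\xi,\delta)^{q_0-2}}{\delta}.$$
We have $\delta^{d/2}\lesssim v(\xi,\delta)\lesssim1$. Summing (1.2) over dyadic $\delta$, we see that $w\in L^{r_1}(B)$ for some $r_1>r$, provided that $q_0$ is close enough to $q$.

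Let $\Omega_j=\Omega\cap\{2^{j-1}<w\le2^j\}$. Since $w\gtrsim1$, only $j\ge-C$ occur. We use Theorem 5.1 with $k=\ell=1$, $s=2c=q_0-2$ and $K=2^j$. For $r<r_2<r_1$ it gives
$$\|E(f1_{\Omega_j})\|_q^q\lesssim2^j|\Omega_j|\lesssim2^{j(1-r_1/r_2)}\,|\Omega|^{1-1/r_2}.$$
The $q$-th roots are summable in $j$, and $1-1/r_2>q/p$. This proves (6.1).

**Case 3: $h\ge2$ and $q>4$.** Here we estimate the $L^p\to L^q$ norm directly. Take $\eta$ from Lemma 2.4 with $i=0$. Let $\delta(\xi)$ be the largest dyadic $\delta\le\eta$ with $\kappa_1(\xi,\delta)>\eta$, and put $\delta(\xi)=0$ if there is none. The set $\{\delta(\xi)\le\delta\}$ is covered by $O(\delta^{-\varepsilon})$ caps of height $\delta$. In particular $\delta(\xi)>0$ almost everywhere.

The set $\{\delta(\xi)=\delta\}$ splits into $O(\delta^{-\varepsilon})$ parts with the following property. In normalized coordinates, and after a rotation, each lies in a cube on which $\partial_1^2\phi_{\xi,\delta}\ge\eta/2$. On such a cube apply the Hausdorff–Young inequality in $x_2,\dots,x_d$, then Minkowski's inequality, and then the planar restriction theorem [Z74], [St93, Ch. IX] on each line parallel to the first axis. That theorem gives $L^p\to L^q$ bounds for $q>4$ and $q\ge3p'$, uniformly for smooth curves with bounded derivatives and curvature bounded below. It applies because $q>(h+1)p'\ge3p'$.

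Scaling back, we find that the norm of $E$ on $L^p(B)$ is at most a constant times
$$\sum_{\delta\ \mathrm{dyadic}}\delta^{-\varepsilon-1/q}\,\sup_{\xi\in B}v(\xi,\delta)^{1/p'-1/q}.$$
By (1.1) this series converges for small $\varepsilon$. The proof of Theorem 1.1 is complete. $\square$
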